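# Analytic weakly mixing pseudo-rotations with few ergodic measures on all toric manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Delaporte constructed real-analytic area-preserving maps of the sphere, the disk and the cylinder with exactly three ergodic measures. We extend this to every even dimension. Every closed toric symplectic manifold carries a real-analytic Hamiltonian diffeomorphism whose only ergodic measures are the volume and the Dirac masses at the fixed points of the torus. The diffeomorphism is weakly mixing, and can be taken arbitrarily close to a rotation on an arbitrarily large complex domain. On $\mathbb{CP}^n$ it has $n+2$ ergodic measures, the least possible number. The main tool is an equivariant Runge theorem for real symplectic maps.

## 1. Introduction

### 1.1. Previous results

Using the conjugation method of Anosov and Katok [AK], Fayad and Katok [FK1] constructed smooth area-preserving maps of the sphere, the disk and the cylinder with exactly three ergodic measures. Le Roux and Seyfaddini [LS] proved the smooth theorem in higher dimension: a closed toric symplectic manifold with $\ell$ torus-fixed points carries a $C^\infty$ Hamiltonian diffeomorphism with exactly $\ell+1$ ergodic measures.

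Berger [B1, B2] made the method work analytically on the three surfaces; see also [D1] and the survey [Fl]. The best analytic result on the number of ergodic measures of such maps is the following.

> **Theorem (Delaporte [D2]).** The sphere, the closed disk and the closed cylinder carry real-analytic symplectomorphisms with exactly three ergodic measures.

In higher dimension there are analytic volume-preserving constructions on tori [BK] and on odd spheres [FK2, Fa], where the circle acts freely. I know of no earlier analytic Hamiltonian diffeomorphism with finitely many ergodic measures on a closed manifold of dimension at least four.

### 1.2. Notation

On $\mathbb C^{2d}$, with coordinates $(z,w)$, put
$$\Omega=i\sum dz_j\wedge dw_j,\qquad y_j=z_jw_j,\qquad \sigma(z,w)=(\bar w,\bar z).$$
The fixed set $V\cong\mathbb C^d$ of $\sigma$ is a real symplectic vector space. Hamilton's equations are $\dot z_j=i\partial_{w_j}H$ and $\dot w_j=-i\partial_{z_j}H$. The functions $y_j$ generate the action
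$$R_\theta(z,w)=(e^{i\theta_j}z_j,\ e^{-i\theta_j}w_j)_j$$
of $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$, which commutes with $\sigma$. Let $B_R\subset\mathbb C^{2d}$ be the closed ball of radius $R$ about $0$.

For a closed subgroup $G\subset\mathbb T^d$, let $\mathcal H_G(R)$ be the set of holomorphic maps $h$ from a neighbourhood of $B_R$ to $\mathbb C^{2d}$ that commute with $G$ and $\sigma$ and satisfy $h^*\Omega=\Omega$. *These maps need not be injective.*

Let $M$ be a closed connected toric symplectic manifold of dimension $2n\ge2$. By Delzant's theorem [Dz], $M$ is a symplectic quotient $X/K$. Here $K\subset\mathbb T^d$ is a subtorus, and $X\subset V$ is a compact level set of the functions $\langle\xi,y\rangle$, $\xi\in\operatorname{Lie}K$, on which $K$ acts freely. This gives $M$ its standard analytic structure.

We identify the torus $T$ acting on $M$ with a subtorus of $\mathbb T^d$ complementary to $K$. Let $F\subset M$ be its finite fixed set, and let $\mathrm{vol}$ be the normalized symplectic volume. Whenever $M$ is involved, radii are so large that $X\subset\operatorname{int}B_R$.

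A map $h\in\mathcal H_K(R)$ fixes $0$, which is the only $K$-fixed point. Being symplectic and equivariant, it preserves the functions $\langle\xi,y\rangle$, and hence $X$. It therefore induces an analytic symplectic map $[h]$ of $M$. This map is a covering that preserves the volume form, so it is a diffeomorphism.

### 1.3. New results

**Theorem A.** *Let $M$ be a closed toric symplectic manifold, and let $\Gamma_0\subset T$ be a finite subgroup, possibly trivial, acting freely on $M\setminus F$. There is a residual set of $\alpha\in T$ with the following property. For every $R$ and every $\varepsilon>0$, there is a real-analytic Hamiltonian diffeomorphism $f$ of $M$, commuting with $\Gamma_0$, such that:*

1. *the ergodic invariant probability measures of $f$ are exactly $\mathrm{vol}$ and the Dirac masses $\delta_p$, $p\in F$;*
2. *$f$ is weakly mixing for $\mathrm{vol}$;*
3. *$f=[\hat f]$, where $\hat f\in\mathcal H_K(R)$ and $\sup_{B_R}|\hat f-R_\alpha|\le\varepsilon$;*
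4. *for $p\in F$, the derivatives $Df(p)$ and $DR_\alpha(p)$ have the same eigenvalues.*

By (1), the only periodic points of $f$ are the points of $F$. Every Hamiltonian diffeomorphism of $\mathbb{CP}^n$ has at least $n+1$ fixed points [Fo], hence at least $n+2$ ergodic measures. Theorem A attains this bound.

The case $n=1$ recovers and strengthens all three cases of Delaporte's theorem.

**Corollary B.** *The sphere, the closed disk and the closed cylinder carry real-analytic symplectomorphisms that have exactly three ergodic measures and are weakly mixing for the area.*

The analytic input is the following theorem.

**Theorem C.** *Let $G\subset\mathbb T^d$ be a closed subgroup. Let $\varphi$ be the time-one map of a smooth, time-dependent, $G$-invariant Hamiltonian on $V$, compactly supported in the open set where $G$ acts freely. Then for every $R$, the restriction of $\varphi$ to $V\cap B_R$ is a $C^\infty$ limit of restrictions of elements of $\mathcal H_G(R)$.*

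Approximation by holomorphic automorphisms preserving a real form is known on spaces with many complete real holomorphic vector fields [BT, DW, DHKW, HK]. Those results do not give equivariance under an arbitrary $G$, which the conjugation method requires.

Our smooth lemma (Lemma 4.1) uses only a circle action. Le Roux and Seyfaddini [LS, §1] left open whether their toric hypothesis is needed. In the smooth category it is not.

**Theorem D.** *A closed connected symplectic manifold of positive dimension with a Hamiltonian circle action whose fixed set $F$ is finite carries a $C^\infty$ Hamiltonian diffeomorphism satisfying (1) and (2).*

I do not prove an analytic version of Theorem D for non-toric manifolds.

### 1.4. Method

Two ideas come from Berger. The first is to compose shears with twists chosen by Runge approximation, in action-angle coordinates [B1]. The second is to absorb gluing errors into a small change of complex structure [B2].

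On a surface, action-angle coordinates degenerate only at fixed points. In higher dimension they degenerate along submanifolds, and these must be moved if they are not to carry invariant measures. We therefore use several coordinate systems, and return to $\mathbb C^{2d}$ after each.

The return is the new step. The real chart $(z,w)=(\sqrt y\,\zeta,\sqrt y/\zeta)$ is branched. The chart $(\zeta,y/\zeta)$ is holomorphic everywhere but does not commute with $\sigma$. We arrange that the part of the image where the real chart fails splits into two disjoint pieces exchanged by $\sigma$. We use a twisted version of the second chart on one piece, and its conjugate on the other.

## 2. Three lemmas from complex analysis

In Sections 2 and 3 the group $G$ is fixed. A map is *symmetric* if it commutes with $G$ and $\sigma$. A *real polynomial* in $y$ is one with real coefficients.

### 2.1. Correcting a small error

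**Lemma 2.1.** *Let $h_\nu:B_{R+1}\to\mathbb C^{2d}$ be smooth symmetric maps with $h_\nu^*\Omega\to\Omega$ in $C^\infty(B_{R+1})$. For large $\nu$ there are smooth maps $\psi_\nu:B_{R+1/2}\to B_{R+1}$, converging in $C^\infty$ to the inclusion, such that $h_\nu\circ\psi_\nu\in\mathcal H_G(R)$.*

*Proof.* Put $\Omega_\nu=h_\nu^*\Omega$. For large $\nu$ the form $\Omega_\nu^d\wedge\overline\Omega{}_\nu^d$ has no zero, so $h_\nu$ is a local diffeomorphism. Let $J_\nu$ be the pull-back of the standard complex structure. Its $(0,1)$-bundle is $\ker\Omega_\nu$, so $J_\nu$ tends to the standard structure in $C^\infty$. Thus $\rho(x)=|x|^2$ is strictly $J_\nu$-plurisubharmonic, and the open ball is Stein for $J_\nu$.

We use Hörmander's estimate in the following form [Dm, VIII.6.1]. On a Stein manifold of dimension $N$ with Kähler form $i\partial\bar\partial\rho$, every $\bar\partial$-closed $(N,1)$-form in $L^2(e^{-\rho})$ has a $\bar\partial$-primitive of no larger norm.

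The form $\Omega_\nu^d$ trivializes the canonical bundle holomorphically, with uniform upper and lower bounds. So we can solve $\bar\partial_{J_\nu}e_\nu=\bar\partial_{J_\nu}\mathrm{id}$, componentwise, with $e_\nu\to0$ in $L^2$. Interior elliptic estimates give $e_\nu\to0$ in $C^\infty_{\rm loc}$.

Average $\gamma^{-1}\circ(\mathrm{id}-e_\nu)\circ\gamma$ over $\gamma\in G\times\langle\sigma\rangle$. Since $\sigma$ is antiholomorphic for both complex structures, the result is a symmetric $J_\nu$-holomorphic map $q_\nu$, and $q_\nu\to\mathrm{id}$. Its inverse is defined on $B_{R+3/4}$ for large $\nu$. There $\Omega'_\nu=(q_\nu^{-1})^*\Omega_\nu$ is a holomorphic symplectic form tending to $\Omega$.

Apply Moser's method to $\Omega+s(\Omega'_\nu-\Omega)$, using the radial primitive of $\Omega'_\nu-\Omega$. This respects $G$ and $\sigma$, which act real-linearly. It gives symmetric holomorphic maps $r_\nu\to\mathrm{id}$ on $B_{R+1/2}$ with $r_\nu^*\Omega'_\nu=\Omega$. Take $\psi_\nu=q_\nu^{-1}\circ r_\nu$. ∎

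### 2.2. A region where the actions have logarithms

Fix $k\in\mathbb Z^d$, a nonempty set $J\subset\{j:k_j\ne0\}$, and a nonempty compact convex set $\Delta\subset\mathbb R^d$ on which $y_j>0$ for $j\in J$.

Write $y\in\mathbb C^d$ as $y=m+tk$, with $t\in\mathbb C$ and $m$ in the complexification of a fixed real complement of $\mathbb Rk$. Let
$$\mathcal D=\{m+tk:\ |m|<r_0,\ t\in\mathbb C\},$$
where $r_0$ is any number such that $\Delta\subset\mathcal D$.

Call a polynomial *monic* if it has degree $e\ge1$ in $t$ and the coefficient of $t^e$ is a nonzero constant. Such a polynomial $g$ satisfies $1+|g|\asymp(1+|t|)^e$ on $\mathcal D$.

**Lemma 2.2.** *There is a real monic polynomial $g$, with $g>7$ on $\Delta$, having the following property. On the component $U$ of $\mathcal D\cap\{\operatorname{Re}g>1\}$ containing $\Delta$, every $y_j$, $j\in J$, has a holomorphic logarithm.*

*Proof.* We add the indices one at a time. For the first index, take a large multiple of $y_j$. Suppose that $g$ and $U$ work for some indices, and let $j$ be a new one. Let $e$ be the degree of $g$ in $t$.

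The ratio $y_j^e/g$ tends to a constant $c\neq0$ as $t\to\infty$, uniformly on $\mathcal D$. Choose $\rho>0$ such that $\operatorname{Re}(y_j^e/(cg))>0$ on $\mathcal D\cap\{|g|\ge\rho\}$. Choose $C>0$ with
$$(1+C)^2+4\rho^2<(2+C)^2.$$
For a large integer $N$ put
$$\tilde g=y_j\Big(\frac{g+C}{2+C}\Big)^N.$$
This polynomial is real and monic, and exceeds $7$ on $\Delta$. Let $\tilde U$ be its associated component. It suffices to prove $\tilde U\subset U$. Indeed, $\tilde g$ and $g+C$ then have positive real parts on $\tilde U$, so $y_j$ has a logarithm there.

If $\tilde U\not\subset U$, there is a path in $\tilde U$ starting in $\Delta$, along which $\operatorname{Re}g\ge1$, and ending where $\operatorname{Re}g=1$. Along this path put $\vartheta=\arg(g+C)$, which starts at $0$. For $i=1,2$ put $\vartheta_i=\arctan\frac{i\rho}{1+C}$.

Suppose that $|\vartheta|\le\vartheta_2$ at the endpoint. Then $|\operatorname{Im}g|\le2\rho$ there. So $y_j$ is bounded independently of $N$, and $|g+C|^2\le(1+C)^2+4\rho^2$. For large $N$ this gives $|\tilde g|<1$, a contradiction.

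Otherwise there is a subpath on which $|\vartheta|$ goes from $\vartheta_1$ to $\vartheta_2$ and stays at least $\vartheta_1$. On it $|g|\ge\rho$. Each of $g$, $y_j^e/(cg)$ and $\tilde g$ has positive real part there, so its argument changes by less than $\pi$. Hence $\arg y_j$ changes by less than $2\pi$, and $N(\vartheta_2-\vartheta_1)<3\pi$. This is false for large $N$. ∎

The set $U$ is invariant under complex conjugation. We choose the logarithms to be real on $\Delta$; they then commute with conjugation. Define
$$\tau=\max\Big(1,\ \frac{\operatorname{Re}g}{\sqrt{1+(\operatorname{Im}g)^2}}\Big)\ \text{ on }U,\qquad \tau=1\ \text{ on }\mathcal D\setminus U.$$
This function is continuous and conjugation-invariant. It is smooth where $\tau>1$, and it exceeds $7$ on $\Delta$.

**Lemma 2.3.**

*(a) There is $\eta>0$ such that $\tau(m+tk)\le3$ and $|t'-t|\le\eta(1+|t|)$ imply $\tau(m+t'k)\le6$.*

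*(b) Every holomorphic function on $U$ is a locally uniform limit of polynomials.*

*(c) Let $a$ be a smooth real function on $\mathbb R^d$ supported in $\Delta$, and let $C\subset\mathcal D\cap\{\tau\le6\}$ be compact. There are real polynomials $a_\nu$ such that $a_\nu\to a$ in $C^\infty_{\rm loc}(\mathbb R^d)$ and $\nabla a_\nu\to0$ uniformly on $C$.*

*Proof.* (a) Suppose that $\tau(m+t'k)>6$, and put $g'=g(m+t'k)$. Then $1+|g'|\le2\operatorname{Re}g'$. On the segment from $t'$ to $t$, monicity gives
$$|g-g'|\le \mathrm{const}\cdot\eta\,(1+|g'|)\le\tfrac1{10}\operatorname{Re}g'$$
if $\eta$ is small. So $\operatorname{Re}g>3\sqrt{1+(\operatorname{Im}g)^2}$ along the segment. The segment therefore stays in $U$, and $\tau(m+tk)>3$.

(b) The polynomial hull of a compact subset of $U$ lies in $\mathcal D\cap\{\operatorname{Re}g>1\}$. Extend the function by zero to the other components of this set, and apply the Oka–Weil theorem.

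(c) We may assume that $C$ is conjugation-invariant. For large $\kappa$, the sector $|\arg(\xi-6)|<\pi/(2\kappa)$ lies in $\{\operatorname{Re}\xi>6\sqrt{1+(\operatorname{Im}\xi)^2}\}$. Let $\lambda(\xi)=\operatorname{Re}(\xi-6)^\kappa$ on this sector and $\lambda=0$ elsewhere. Then $\lambda$ is subharmonic.

The function equal to $\lambda\circ g$ on $U$ and to zero elsewhere is plurisubharmonic on $\mathcal D$. It vanishes on $C$ and is positive on $\Delta$. In a convex domain, the plurisubharmonic hull of a compact set equals its holomorphic hull [Hö, Theorem 4.3.4], hence its polynomial hull. So for each point of $\Delta$ there is a polynomial $p$ with $|p|>1$ at that point and $|p|<1$ on $C$.

By compactness, a finite sum
$$q(y)=\sum_i\big(p_i(y)\overline{p_i(\bar y)}\big)^N$$
with $N$ large is a real polynomial with $q>2$ on $\Delta$ and $|q|<1/2$ on $C$.

Let $\chi:\mathbb R\to\mathbb R$ be smooth, zero on $[-1,1]$, and one on $[2,\infty)$. Then $a=a\cdot\chi(q)$. Fix a compact set $Q\subset\mathbb R^d$ and an integer $r\ge1$. First choose a real polynomial $b$ that is $C^r$-close to $a$ on $Q$.

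Next choose a real polynomial $c$ in one variable that is $C^r$-close to $\chi$ on an interval containing $q(Q)\cup\{0\}$, and $C^1$-close to $0$ on the disc $|\xi|\le1/2$. To obtain it, apply Mergelyan's theorem to the $r$-th derivative on the union of the disc and the interval, symmetrize, and integrate. The polynomial $b\cdot c(q)$ gives the required approximation. ∎

## 3. Proof of Theorem C

### 3.1. The algebra of approximable Hamiltonians

Call a diffeomorphism of $V$ *$R$-approximable* if it satisfies the conclusion of Theorem C for this $R$. Call it *approximable* if this holds for all $R$. Both properties pass to $C^\infty_{\rm loc}$ limits.

Approximable maps are closed under composition. Indeed, first approximate the inner map by some $h$ on $B_R$, and then approximate the outer map on a ball containing $h(B_R)$.

Let $\mathfrak g$ be the set of smooth, real, compactly supported, $G$-invariant functions on $V$ whose flows are approximable at all real times. It is closed under $C^\infty$ limits with supports in a fixed compact set. By the Lie–Trotter product formula it is a vector space. It is invariant under composition with the flows of its elements, so differentiation shows that it is closed under Poisson brackets. Put $\mathfrak g_{\mathbb C}=\mathfrak g+i\mathfrak g$.

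Every smooth, real, compactly supported $\mathbb T^d$-invariant function lies in $\mathfrak g$. To see this, approximate it on $V\cap B_R$ by real polynomials $a(y)$. Their flows $x\mapsto R_{s\nabla a(y)}x$ extend to entire symmetric symplectic maps.

Say that $H$ has *weight* $k$ if $H\circ R_\theta=e^{i\langle k,\theta\rangle}H$. We fix the sign of the bracket so that in this case
$$\{b(y),H\}=i\,(k\cdot\nabla b)\,H.$$

**Lemma 3.1.** *If $H,H'\in\mathfrak g_{\mathbb C}$ have weights $k,k'$, then $HH'\in\mathfrak g_{\mathbb C}$. Also $b(y)H\in\mathfrak g_{\mathbb C}$ for every smooth function $b$.*

*Proof.* Functions of weight zero have been treated. If $k\ne0$, then $ibH=\{\tilde b(y),H\}$, where $\tilde b$ is a primitive of $b$ in the direction $k$, cut off outside a large ball. This proves the second assertion.

If $k+k'\ne0$, take $b$ linear with $(k+k')\cdot\nabla b=1$. By the Leibniz rule,
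$$\{bH,H'\}-\{H,bH'\}=\{b,HH'\}=iHH'.\qquad∎$$

### 3.2. The basic Hamiltonians

Let $\Lambda\subset\mathbb Z^d$ be the group of characters trivial on $G$. Let $k\in\Lambda\setminus\{0\}$, and write $\zeta_j=z_j/|z_j|$ on $V$. We consider two cases:

- **(I)** $J=\{j:k_j\ne0\}$ and $u=\prod_{j\in J}\zeta_j^{k_j}$.
- **(II)** $k_l=1$ for some $l$, $J=\{j\ne l:k_j\ne0\}$, and $u=z_l\prod_{j\in J}\zeta_j^{k_j}$.

Case (II) provides flows that move the hyperplane $z_l=0$.

**Proposition 3.2.** *In both cases, $b(y)u\in\mathfrak g_{\mathbb C}$ for every $b\in C_c^\infty(\mathbb R^d)$ supported in $\{y_j>0\text{ for }j\in J\}$.*

*Proof.* **Step 1: the model.** Let $Y$ be obtained from $\mathbb C^{2d}$ by replacing the $(z_j,w_j)$-plane, for each $j\in J$, by $\mathbb C^*\times\mathbb C$. On such a factor we use coordinates $(\zeta_j,y_j)$, the form $i\,d\zeta_j\wedge dy_j/\zeta_j$, and the involution $(1/\bar\zeta_j,\bar y_j)$. The circle acts by rotating $\zeta_j$.

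Let $Y_{\mathbb R}$ be the real locus. Polar coordinates identify its part $\{y_j>0,\ j\in J\}$ with the corresponding part of $V$.

The function $u$ is holomorphic on $Y$, and so is $v=\overline{u\circ\sigma}$. We have $uv=1$ in case (I) and $uv=y_l$ in case (II).

The Hamiltonian $u+v$ has a complete flow $A_s$, which is symmetric for real $s$. It fixes the $\zeta_j$. In case (II) it translates $u$ and $v$ by $is$ and $-is$. In both cases
$$y\circ A_s=y+\big(-is(u-v)+\epsilon s^2\big)k,\tag{3.1}$$
where $\epsilon=0$ in case (I) and $\epsilon=1$ in case (II).

Let $W_a$ be the time-one map of a Hamiltonian $a(y)$. It preserves $y$ and rotates by the angle $\nabla a(y)$. If $a$ is a polynomial, $W_a$ is a $\mathbb T^d$-equivariant symplectic automorphism of $Y$. It is symmetric if $a$ is real.

Fix a smooth real function $a$ supported in a compact convex set $\Delta\subset\{y_j>0,\ j\in J\}$, and fix $R$.

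**Claim.** *There is $\delta>0$ such that, for every $N$, all $s_i\in[-\delta,\delta]$ and all $c_i\in\mathbb R$, the map*
$$\varphi=\varphi_N\circ\dots\circ\varphi_1,\qquad\varphi_i=A_{-s_i}W_{c_ia}A_{s_i},$$
*regarded as a compactly supported diffeomorphism of $V$, is $R$-approximable.*

The Claim implies the proposition. Indeed, $\varphi_i$ is the time-$c_i$ map of $a(y)\circ A_{s_i}$. By the product formula, the flow of $(a(y)\circ A_s-a(y))/s$ is $R$-approximable for $0<s\le\delta$. Let $s\to0$. Since $R$ is arbitrary, (3.1) gives $i(u-\bar u)(k\cdot\nabla a)\in\mathfrak g$.

A bracket with a suitable function of $y$ then gives $(u+\bar u)(k\cdot\nabla a)\in\mathfrak g$. So $(k\cdot\nabla a)u\in\mathfrak g_{\mathbb C}$. Choose $a$ with $k\cdot\nabla a=1$ on the support of $b$, and apply Lemma 3.1.

We now prove the Claim. If $J$ is empty, then $Y=\mathbb C^{2d}$, and it suffices to approximate $a$ by real polynomials. Assume that $J\ne\emptyset$.

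**Step 2: the charts.** Apply Section 2.2 with $\mathcal D\supset\Delta\cup y(B_{R+1})$. From now on we work in the part of $Y$ over $\mathcal D$, which $A_s$ and the twists preserve. Through $y$, we regard $\tau$ as a function on this part and on $B_{R+1}$.

Define $\iota:Y\to\mathbb C^{2d}$ by $(z_j,w_j)=(\zeta_j,y_j/\zeta_j)$ for $j\in J$, keeping the other coordinates. It is holomorphic, symplectic and $\mathbb T^d$-equivariant. Over $U$ put
$$\mathcal L=\tfrac12\sum_{j\in J}(y_j\log y_j-y_j),\qquad\pi=\iota\circ W_{-i\mathcal L}.$$
Thus $\pi$ is given by $(z_j,w_j)=(\sqrt{y_j}\,\zeta_j,\sqrt{y_j}/\zeta_j)$ for $j\in J$. It is a symmetric symplectic biholomorphism between the parts of $Y$ and of $\mathbb C^{2d}$ over $U$. On real points it is the polar coordinate map.

Consider the following subsets of $Y$:
$$C_0=\pi^{-1}(B_{R+1}\cap\{\tau\ge4\}),\qquad C_*=C_0\cap\{\tau\le5\},$$
$$E=\{\tau\le3,\ |u|=|v|\}.$$
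The first two are compact. The third is closed in the part of $Y$ over $\mathcal D$, and is disjoint from $C_0$. Fix a compact neighbourhood $C_*^+$ of $C_*$ on which $\tau<6$.

Choose $\delta$ so that, for $|s|\le\delta$,
$$\tau\circ A_s\le6\ \text{ on }E\cup C_*^+,\qquad \tau\circ A_s>6\ \text{ on }Y_{\mathbb R}\cap\{y\in\Delta\}.\tag{3.2}$$
On the two compact sets this follows from continuity. On $E$ we have $|u|=|v|=|uv|^{1/2}\le\mathrm{const}\cdot(1+|t|)$, so it follows from (3.1) and Lemma 2.3(a).

In particular, each $\varphi_i$ has compact support in $Y_{\mathbb R}\cap\{\tau>6\}$, and defines a diffeomorphism of $V$.

**Step 3: avoiding $E$.** We construct symmetric symplectic automorphisms $\Phi$ of $Y$ such that:

- (i) $\Phi(C_0)\cap E=\emptyset$;
- (ii) $\Phi$ is arbitrarily close to the identity on a fixed neighbourhood of $C_*$;
- (iii) $\Phi$ is arbitrarily close to $\varphi$ in $C^\infty_{\rm loc}(Y_{\mathbb R})$.

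We take $\Phi=\Phi_N\circ\dots\circ\Phi_1$ with $\Phi_i=A_{-s_i}W_{a_i}A_{s_i}$, and choose the real polynomials $a_i$ successively.

Suppose that the compact set $C_{i-1}=\Phi_{i-1}\cdots\Phi_1(C_0)$ is disjoint from $E$. By Lemma 2.3(c), choose $a_i$ close to $c_ia$ in $C^\infty_{\rm loc}(\mathbb R^d)$, with gradient very small on the compact set
$$y\big(A_{s_i}(C_{i-1}\cup C_*^+)\big)\cap\{\tau\le6\}.$$

Let $x\in C_{i-1}$. If $\tau(A_{s_i}x)\le6$, then $\Phi_i(x)$ is uniformly close to $x$, so it is not in $E$. If $\tau(A_{s_i}x)>6$, the same inequality holds at $\Phi_i(x)$, because $\Phi_i$ preserves $y\circ A_{s_i}$. Then $\Phi_i(x)\notin E$ by (3.2). This proves (i) by induction.

By (3.2), each $\Phi_i$ is also as close as we wish to the identity on $C_*^+$. This gives (ii), with derivatives by Cauchy's estimates. Property (iii) holds by construction.

**Step 4: returning to $\mathbb C^{2d}$.** Fix such a map $\Phi$. By Lemma 2.3(b), choose a polynomial $P$ close to $\mathcal L$ near the compact set $y(\Phi(C_0))\cap\{\tau\ge2\}$. Put
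$$\pi_+=\iota\circ W_{-iP},\qquad\pi_-=\sigma\circ\pi_+\circ\sigma.$$
These maps are holomorphic, symplectic and $\mathbb T^d$-equivariant on all of $Y$. As $P\to\mathcal L$, both tend to $\pi$ near $\Phi(C_0)\cap\{\tau\ge2\}$.

Let $\chi:\mathbb R\to[0,1]$ be smooth, zero on $(-\infty,2]$ and one on $[5/2,\infty)$. On the complement of $E$ define
$$\Psi=\begin{cases}\pi&\text{if }\tau>5/2,\\ \chi(\tau)\,\pi+(1-\chi(\tau))\,\pi_\pm&\text{if }\tau<3\text{ and }\pm(|u|-|v|)>0.\end{cases}$$
A term whose coefficient vanishes is omitted. The map $\Psi$ is well defined and smooth. It is symmetric, because $G$ preserves $u$ and $v$, while $\sigma$ exchanges $|u|$ and $|v|$. By (i), it is defined near $\Phi(C_0)$.

As $P\to\mathcal L$, we have $\Psi^*\Omega\to\Omega$ in $C^\infty$ on $\Phi(C_0)$. Indeed, $\Psi$ is exactly symplectic outside $\{2\le\tau\le5/2\}$, and it tends to $\pi$ near that set.

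On $B_{R+1}$ define the smooth symmetric map
$$h(x)=\chi(\tau-2)\,\Psi\Phi\pi^{-1}(x)+\big(1-\chi(\tau-2)\big)\,x.$$
It has the following properties.

- Where $\tau\le4$, it is the identity.
- Where $4\le\tau\le5$, property (ii) gives $\Psi\Phi\pi^{-1}=\pi\Phi\pi^{-1}$, and $h$ is close to the identity.
- Where $\tau\ge9/2$, it equals $\Psi\Phi\pi^{-1}$.

So by choosing first $\Phi$ and then $P$, we make $h^*\Omega$ arbitrarily $C^\infty$-close to $\Omega$.

Finally, $\varphi$ is supported in $\{\tau>6\}$. By (iii), the real points of $C_0$ are therefore sent by $\Phi$ into $\{\tau>3\}$, where $\Psi=\pi$. Hence $h$ is arbitrarily $C^\infty$-close to $\varphi$ on $V\cap B_{R+1}$. Lemma 2.1 now proves the Claim. ∎

### 3.3. End of the proof

For $I\subset\{1,\dots,d\}$, let $\mathbb T^I$ be the coordinate subtorus. It is the stabilizer of the points of $V$ whose vanishing coordinates are exactly those in $I$. Thus $G$ acts freely at these points exactly when $G\cap\mathbb T^I$ is trivial.

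Assume that this holds. Then $\mathbb T^I$ embeds in $\mathbb T^d/G$, so the restriction map $\Lambda\to\mathbb Z^I$ is onto. For $l\in I$, choose $k^{(l)}\in\Lambda$ restricting to the $l$-th basis vector. Let $u_l$ be the associated function of type (II).

On $\{y_j>0,\ j\notin I\}$, every $G$-invariant monomial factors as
$$z^p\bar z^q=\prod_{j\notin I}y_j^{(p_j+q_j)/2}\ \prod_{l\in I}u_l^{p_l}\bar u_l^{\,q_l}\ \prod_{j\notin I}\zeta_j^{k_j},$$
where $k=p-q-\sum_{l\in I}(p_l-q_l)k^{(l)}\in\Lambda$. The last product is either $1$ or a function of type (I).

Let $b\in C_c^\infty(\mathbb R^d)$ be supported in $\{y_j>0,\ j\notin I\}$. Multiply each factor by a cutoff in $y$, compactly supported in the same open set and equal to $1$ on the support of $b$. Proposition 3.2 and Lemma 3.1 then give $b(y)z^p\bar z^q\in\mathfrak g_{\mathbb C}$.

Invariant polynomials are $C^\infty_{\rm loc}$-dense in invariant smooth functions. So $b(y)H\in\mathfrak g_{\mathbb C}$ for every smooth $G$-invariant $H$. By a partition of unity in $y$, the space $\mathfrak g$ contains every smooth real invariant function compactly supported in the free locus.

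The time-one map of a time-dependent Hamiltonian is a $C^\infty$ limit of compositions of flows of its frozen Hamiltonians. This proves Theorem C. ∎

If a finite group $\Gamma$ acts on a symplectic manifold $N$, write $\operatorname{Ham}^\Gamma_c(N)$ for the group of time-one maps of compactly supported $\Gamma$-invariant time-dependent Hamiltonians.

**Corollary 3.3.** *Let $\Gamma\subset T$ be finite and act freely on $M\setminus F$. For every $R$, each element of $\operatorname{Ham}_c^\Gamma(M\setminus F)$ is a $C^\infty$ limit of maps $[h]$ with $h\in\mathcal H_{K\Gamma}(R)$.*

*Proof.* The group $G=K\Gamma$ acts freely on the part of $X$ over $M\setminus F$. Lift the Hamiltonian to $X$, extend it with compact support in the free locus, and average over $G$. Its flow induces the given flow on $M$. Apply Theorem C. ∎

## 4. A smooth equidistribution lemma

In this section $M$ is any closed connected symplectic manifold of dimension $2n\geq2$, with a symplectic circle action $(S_t)_{t\in\mathbb R/\mathbb Z}$ whose fixed set $F$ is finite and nonempty.

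Let $\mathcal I$ be the compact set of $S$-invariant probability measures. Let $\mathcal C$ be the convex hull of $\mathrm{vol}$ and the $\delta_p$, $p\in F$. We give $M$ a metric of diameter at most $1$, and use the Kantorovich distance between measures on $M$ and on $M\times M$.

**Lemma 4.1.** *Let $\Gamma$ be a finite abelian group of symplectomorphisms commuting with $S$ and acting freely on $M\setminus F$. For every $\varepsilon>0$ there are $\varphi\in\operatorname{Ham}_c^\Gamma(M\setminus F)$ and $t\in\mathbb R/\mathbb Z$ such that:*

*(a) $\operatorname{dist}(\varphi_*\nu,\mathcal C)<\varepsilon$ for every $\nu\in\mathcal I$;*

*(b) $\operatorname{dist}\big((\varphi,\varphi S_t)_*\mathrm{vol},\ \mathrm{vol}\otimes\mathrm{vol}\big)<\varepsilon$.*

For toric manifolds, part (a) is essentially the main proposition of [LS]. Our proof permutes small cubes, as in Katok's Basic Lemma [Ka]. As in [FK1, LS, D2], every orbit is controlled by making the exceptional set transverse to the orbits.

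*Proof.* It suffices to obtain errors bounded by a fixed multiple of $\varepsilon$.

A *flow chart* is a Darboux chart in which the generator of $S$ is the constant vector $\mathbf 1=(1,\dots,1)$. Such charts exist near every point outside $F$. This follows from the symplectic flow-box theorem and the transitivity of $\mathrm{Sp}(2n,\mathbb R)$ on nonzero vectors. We use two estimates.

**(A)** If a compact set $\Sigma$ meets each orbit in a null set of times, then the $\nu$-measure of its $\delta$-neighbourhood tends to $0$ with $\delta$, uniformly in $\nu\in\mathcal I$. Indeed, $\nu(\Sigma)=0$ by invariance and Fubini's theorem. Uniformity follows from the compactness of $\mathcal I$.

**(B)** Let $Q$ be a compact subset of a flow chart, and let $0<\eta<1$. For small $\delta$, the points of $Q$ having some coordinate within $\eta\delta/2$ of $\delta\mathbb Z$ form a set of $\nu$-measure at most $2n\eta$, for all $\nu\in\mathcal I$. Indeed, an orbit segment of duration $\delta$ spends at most this fraction of its time in that set.

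**Step 1: cubes.** Remove from $M$ a $\Gamma$-invariant union of small disjoint open balls about the points of $F$, of diameters and total volume less than $\varepsilon$. What remains is compact and connected.

Cover it by open sets $O_1,\dots,O_m$ that meet it, each a round ball relatively compact in a flow chart. Take them so small that each $\overline O_j$ is disjoint from its nontrivial $\Gamma$-translates. Then $N=\bigcup_j\Gamma O_j$ is open and connected.

A line meets a sphere in at most two points, so (A) applies to $\Sigma=\bigcup_j\Gamma\,\partial O_j$. The $\Gamma$-translates of the sets
$$P_j=O_j\setminus\bigcup_{l<j}\Gamma\overline O_l$$
are pairwise disjoint and cover $N\setminus\Sigma$.

In the chart of $O_j$, take the closed cubes of a fine grid that lie in $P_j$, using the same mesh for all $j$. Shrink them concentrically by the factor $1-\eta$, and add their $\Gamma$-translates. Choose first $\eta$ and then the mesh small.

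By (A) and (B), we obtain disjoint closed cubes $Q_a=\iota_a([0,\ell]^{2n})\subset N$, where the $\iota_a$ are flow charts, such that
$$\operatorname{diam}Q_a<\varepsilon,\qquad\nu\Big(N\setminus\bigcup_a Q_a\Big)<\varepsilon\quad(\nu\in\mathcal I).$$
The group $\Gamma$ acts freely on the index set, and $\iota_{\gamma a}=\gamma\iota_a$. So we may identify the index set with an abelian group $\mathsf A=\Gamma\times\mathbb Z/m'\mathbb Z$ on which $\Gamma$ acts by translation.

**Step 2: cells.** For a large integer $L$, divide each $Q_a$ into cubes of side $\delta=\ell/L$, and shrink these concentrically by a fixed factor $1-\eta'$. Call the resulting closed cubes *cells*, and denote them by $c(a,i)$, where $i\in\{0,\dots,L-1\}^{2n}$. Let $Z$ be their union.

By (B), we can fix $\eta'$ so that $\nu(N\setminus Z)<2\varepsilon$ for all large $L$ and all $\nu\in\mathcal I$.

*For large $L$, every $\Gamma$-equivariant permutation of the cells is realized by an element of $\operatorname{Ham}^\Gamma_c(N)$.*

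To prove this, enlarge the $Q_a$ slightly to disjoint cubes $Q_a^+\subset N$, and extend the grid of cells to them.

Two adjacent cells can be exchanged inside the union of their grid cubes. In the relevant symplectic coordinate plane, use a compactly supported Hamiltonian that makes a half-turn along centrally symmetric convex curves covering the two shrunken squares. Multiply it by a cutoff in the other variables, equal to $1$ near the cells. Composing such exchanges, and copying them by $\Gamma$, realizes every permutation of the cells within one $Q_a^+$.

Fix a point $x_0$ with $\iota_a(x_0)\in\operatorname{int}Q_a^+\setminus Q_a$ for all $a$. The manifold $N'=N\setminus\bigcup Q_a$ is connected. For all $a,a'$ there is $\psi\in\operatorname{Ham}_c^\Gamma(N')$ with $\psi\iota_a=\iota_{a'}$ near $x_0$. Indeed, by rescaling and the connectedness of $N'$ and $\mathrm{Sp}(2n,\mathbb R)$, the two germs are joined by a path of Darboux germs. Cut off the local Hamiltonians generating this path near the moving base point, and sum over $\Gamma$.

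These finitely many maps $\psi$ do not depend on $L$. So for large $L$ there is an index $i_0$ of the extended grid such that $\psi(c(a,i_0))=c(a',i_0)$ for each pair $a,a'$.

For a cell $c\subset Q_a$, let $e_c$ be the equivariant exchange of $c$ with $c(a,i_0)$. The following two maps preserve all cells of $Z$ outside the orbits named.

- If $c'\subset Q_{a'}$ and $a'\notin\Gamma a$, then $(\psi e_c)^{-1}e_{c'}(\psi e_c)$ exchanges $\gamma c$ with $\gamma c'$ for every $\gamma\in\Gamma$.
- If $a'=\gamma a$, then $e_c^{-1}\psi e_c$ translates the orbit of $c$ by $\gamma$.

Together with the permutations within one cube, these generate all equivariant permutations.

**Step 3: the permutation.** Put $p=|\mathsf A|^2$. Choose a $p$-periodic sequence $\kappa:\mathbb Z\to\mathsf A$ such that $(\kappa(r),\kappa(r+1))$ takes each value in $\mathsf A^2$ exactly once per period. An Eulerian circuit in the complete directed graph with loops on $\mathsf A$ gives such a sequence. By Step 2 there is $\varphi\in\operatorname{Ham}_c^\Gamma(N)$ with
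$$\varphi(c(a,i))=c(a+\kappa(i_1),i).$$

Let $Z_{a,r}$ be the union of the cells in $Q_a$ with $i_1\equiv r\pmod p$. The map $S_\delta$ sends $c(a,i)$ to $c(a,i+\mathbf1)$. So it sends $Z_{a,r}$ into $Z_{a,r+1}$, except for cells adjacent to $\partial Q_a$. By (A) applied to $\partial Q_a$,
$$\nu(Z_{a,r})=\nu(Z\cap Q_a)/p+o(1)\qquad(L\to\infty),\tag{4.1}$$
uniformly in $\nu\in\mathcal I$.

The sequence $\kappa$ takes each value equally often. Hence $\varphi_*(\nu|_Z)$ gives each $Q_b$ the mass $\nu(Z)/|\mathsf A|+o(1)$. The $Q_b$ have equal volumes, total volume greater than $1-2\varepsilon$, and diameters less than $\varepsilon$. So $\varphi_*(\nu|_Z)$ is within $3\varepsilon+o(1)$ of $\nu(Z)\,\mathrm{vol}$.

The measure $\nu|_{M\setminus N}$ is not moved by $\varphi$, and is supported within distance $\varepsilon$ of $F$. The remaining mass is less than $2\varepsilon$. This proves (a).

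For (b), take $t=\delta$. Given $a,b,b'\in\mathsf A$, exactly one residue $r$ satisfies $a+\kappa(r)=b$ and $a+\kappa(r+1)=b'$. By (4.1), the image of $\mathrm{vol}|_Z$ under $(\varphi,\varphi S_\delta)$ therefore gives each $Q_b\times Q_{b'}$ the mass $\mathrm{vol}(Z)/p+o(1)$. Since $\mathrm{vol}(Z)>1-3\varepsilon$, this proves (b). ∎

## 5. The dynamical theorems

### 5.1. Proof of Theorem A

The stabilizers in $T$ of the points of $M\setminus F$ form a finite family of proper subtori. Choose a circle $S\subset T$ contained in none of them. Its fixed set is $F$.

Call $\beta\in T$ *good* if it lies in none of these subtori and has prime order not dividing $|\Gamma_0|$. Good elements are dense in $T$. If $\beta$ is good, then $\Gamma_0\times\langle\beta\rangle$ acts freely on $M\setminus F$, because both factors do and their orders are coprime.

Fix $R$ and $0<\varepsilon<1$. Let $\mathcal E$ be the space of continuous maps $B_R\to\mathbb C^{2d}$ that are holomorphic and symplectic in the interior and commute with $\sigma$, $K$ and $\Gamma_0$. It is complete for the uniform distance.

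It suffices to find $\hat f\in\mathcal E$ for a residual set of $\alpha$ depending on $R$ and $\varepsilon$. We can then intersect these sets over integer $R$ and rational $\varepsilon$, and restrict to smaller balls.

**Open conditions.** Let $\mathcal U_j\subset\mathcal E$ consist of the maps $\hat f$ for which $f=[\hat f]$ satisfies, for some $N,N'\ge1$,
$$\sup_{x\in M}\operatorname{dist}\Big(\frac1N\sum_{i=0}^{N-1}\delta_{f^ix},\ \mathcal C\Big)<\frac1j,\qquad\operatorname{dist}\big((\mathrm{id},f^{N'})_*\mathrm{vol},\ \mathrm{vol}\otimes\mathrm{vol}\big)<\frac1j.\tag{5.1}$$
This set is open.

Suppose that a volume-preserving diffeomorphism $f$ fixes $F$ pointwise and satisfies (5.1) for every $j$. Every invariant probability measure is an average of the empirical measures in (5.1). By convexity it lies in $\mathcal C$. Thus $\mathcal C$ is the set of invariant probability measures, and its extreme points are the ergodic ones. This is (1).

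The second inequality gives a sequence $N'_j$ along which
$$\int(\phi\circ f^{N'_j})\,\bar\phi\ d\mathrm{vol}\longrightarrow\Big|\int\phi\ d\mathrm{vol}\Big|^2$$
for all continuous $\phi$, hence for all $\phi\in L^2$. So $f$ has no nonzero eigenfunction of mean zero. This is (2).

**The inductive step.** A *stage* consists of:

- a map $h\in\mathcal H_{K\Gamma_0}(R+1)$ such that $[h]$ fixes $F$ pointwise;
- nonempty open sets $O\subset T$ and $\mathcal V\subset\mathcal E$;
- a continuous family $\hat f_\beta\in\mathcal V$, $\beta\in O$, with
$$\sup_{B_R}|\hat f_\beta-R_\beta|<\varepsilon,\qquad h\circ\hat f_\beta=R_\beta\circ h.$$

In particular, $[\hat f_\beta]=[h]^{-1}R_\beta[h]$.

**Lemma 5.1.** *Given a stage and $j\ge1$, there is a stage $(h',O',\mathcal V',\hat f')$ such that $\overline{O'}\subset O$ and $\overline{\mathcal V'}\subset\mathcal V\cap\mathcal U_j$, and such that $O'$ and $\mathcal V'$ have diameters less than $1/j$.*

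*Proof.* Choose a good element $\beta_0\in O$, and put $\Gamma=\Gamma_0\times\langle\beta_0\rangle$. Let $\varphi$ and $t$ be given by Lemma 4.1, with a very small error.

Choose $R'$ with $h(B_{R+1})\subset\operatorname{int}B_{R'}$. By Corollary 3.3, there is $h_1\in\mathcal H_{K\Gamma}(R')$ with $[h_1]$ very close to $\varphi^{-1}$. The map $[h_1]$ commutes with $\Gamma$, so it permutes the fixed set $F$ of $\Gamma$. Being close to $\varphi^{-1}$, it fixes $F$ pointwise.

Put $h'=h_1\circ h$ and $H=[h']^{-1}$. The diffeomorphism $[h]^{-1}$ is fixed in advance, and preserves $\mathrm{vol}$ and $\mathcal C$. So we can choose the errors small enough that
$$\sup_{\nu\in\mathcal I}\operatorname{dist}(H_*\nu,\mathcal C)<\frac1j,\qquad\operatorname{dist}\big((H,HS_t)_*\mathrm{vol},\ \mathrm{vol}\otimes\mathrm{vol}\big)<\frac1j.\tag{5.2}$$

Since $h_1$ commutes with $R_{\beta_0}$, we have $h'\hat f_{\beta_0}=R_{\beta_0}h'$. For $\xi\in\operatorname{Lie}T$, let $X_\xi$ be the Hamiltonian vector field of $\langle\xi,y\circ h'\rangle$. It is holomorphic near $B_{R+1}$, and its real-time flow commutes with $\sigma$, $K$ and $\Gamma_0$.

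The compact set $\hat f_{\beta_0}(B_R)$ lies in the interior of $B_{R+1}$. So for small $\xi$ we may define
$$\hat f'_{\beta_0+\xi}=\exp(X_\xi)\circ\hat f_{\beta_0}.$$
For $\beta$ near $\beta_0$, this is a continuous family in $\mathcal V$ with $\sup|\hat f'_\beta-R_\beta|<\varepsilon$ and $h'\hat f'_\beta=R_\beta h'$. No injectivity of $h'$ is needed here.

Choose such a $\beta\in O$ generating a dense subgroup of $T$. Then $[\hat f'_\beta]=HR_\beta H^{-1}$. The empirical measures of $R_\beta$ converge, uniformly in the starting point, to the Haar measures of the $T$-orbits, which lie in $\mathcal I$. Also, positive powers of $R_\beta$ approximate $S_t$. So (5.2) gives $\hat f'_\beta\in\mathcal U_j$.

Take for $\mathcal V'$ a small ball about $\hat f'_\beta$, and then for $O'$ a small neighbourhood of $\beta$. ∎

**The limit.** We use the Banach–Mazur theorem [Ke, Theorem 8.33]. Two players alternately choose nested nonempty open subsets of $T$. If the second player can force their intersection to lie in a given set, then that set is residual.

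The second player starts from the stage $h=\mathrm{id}$, $O=T$, $\mathcal V=\mathcal E$, $\hat f_\beta=R_\beta$. At move $j$, she restricts the current stage to her opponent's open set, applies Lemma 5.1, and plays $O'$.

The open sets shrink to a point $\alpha$. The maps $\hat f_\alpha$ of the successive stages converge to some $\hat f\in\bigcap_j\mathcal U_j$, and $\sup_{B_R}|\hat f-R_\alpha|\le\varepsilon$. This gives (3).

By Cauchy's estimates, $f=[\hat f]$ is a $C^\infty$ limit of conjugates of $R_\alpha$ by symplectomorphisms fixing $F$ pointwise. Hence $f$ fixes $F$ pointwise and satisfies (4). Properties (1) and (2) follow from the open conditions.

Finally, the symplectomorphism group is locally path connected, so $f$ lies in its identity component. Toric manifolds are simply connected, so $f$ is Hamiltonian. ∎

### 5.2. Proof of Corollary B

Apply Theorem A to the sphere, with $\Gamma_0$ generated by the half-turn and with $\alpha$ an irrational angle. This settles the sphere.

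Use area-preserving cylindrical coordinates $(\theta,y)$, $0\le y\le1$. The coordinate $z=\sqrt y\,e^{i\theta}$ identifies the sphere minus its north pole analytically with the open unit disk. Since $f$ commutes with the half-turn, its Taylor series at $z=0$ has only terms $c_{ab}z^a\bar z^b$ with $a+b$ odd. Hence
$$f(\sqrt y\,e^{i\theta})=\sqrt y\,A(\theta,y),\qquad A=\sum c_{ab}\,y^{(a+b-1)/2}e^{i(a-b)\theta}.$$
The function $A$ is analytic across $y=0$, and $A(\theta,0)=Df(0)e^{i\theta}\ne0$.

In cylindrical coordinates $f$ is $(\theta,y)\mapsto(\arg A,\ y|A|^2)$, which therefore extends analytically across $y=0$. The same holds for $f^{-1}$, and at the north pole.

Replacing one pole, or both, by a circle thus gives an analytic symplectomorphism of the closed disk, or of the closed cylinder. By (4), the derivative at each pole is linearly conjugate to an irrational rotation. So each boundary circle carries exactly one invariant probability measure, which replaces the Dirac mass at that pole. Away from the poles the dynamics is unchanged. Hence there are exactly three ergodic measures, and the area is weakly mixing. ∎

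### 5.3. Proof of Theorem D

Let $\mathcal A$ be the closure, in the group of $C^\infty$ diffeomorphisms, of the maps $HS_\beta H^{-1}$ with $H\in\operatorname{Ham}_c(M\setminus F)$ and $\beta\in\mathbb R/\mathbb Z$. It is a Baire space. The action has finitely many stabilizers, so its subgroups of large prime order act freely on $M\setminus F$.

Let $\beta_0$ generate such a subgroup $\Gamma$, and fix $H$ and $j$. Take $\varphi$ from Lemma 4.1 with a sufficiently small error. For irrational $\beta$, the map $(H\varphi)S_\beta(H\varphi)^{-1}$ satisfies (5.1), as in the proof of Lemma 5.1. It tends to $HS_{\beta_0}H^{-1}$ as $\beta\to\beta_0$.

Thus (5.1) defines an open dense subset of $\mathcal A$ for each $j$, and a generic element of $\mathcal A$ satisfies (1) and (2).

The moment map is a Morse function with only even indices, so $M$ is simply connected. As in Section 5.1, the elements of $\mathcal A$ are therefore Hamiltonian. ∎

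## References

- [AK] D. Anosov, A. Katok, *New examples in smooth ergodic theory. Ergodic diffeomorphisms*, Trans. Moscow Math. Soc. 23 (1970).
- [BK] S. Banerjee, P. Kunde, *Real-analytic AbC constructions on the torus*, Ergodic Theory Dynam. Systems 39 (2019).
- [B1] P. Berger, *Analytic pseudo-rotations*, arXiv:2210.03438.
- [B2] P. Berger, *Analytic pseudo-rotations II: a principle for spheres, disks and annuli*, preprint, 2024.
- [BT] P. Berger, D. Turaev, *Generators of groups of Hamiltonian maps*, Israel J. Math.
- [D1] Y. Delaporte, *Analytic pseudo-rotations displaying ergodicity or emergence on the sphere and disk*, arXiv:2507.13029.
- [D2] Y. Delaporte, *Analytic symplectomorphisms displaying minimal ergodicity on the sphere, cylinder and disk*, arXiv:2603.06053.
- [Dz] T. Delzant, *Hamiltoniens périodiques et images convexes de l'application moment*, Bull. Soc. Math. France 116 (1988).
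- [Dm] J.-P. Demailly, *Complex Analytic and Differential Geometry*, online book.
- [DHKW] F. Deng, G. Huang, F. Kutzschebauch, E. F. Wold, *Holomorphic approximation for real diffeomorphism groups*, arXiv:2608.12565.
- [DW] F. Deng, E. F. Wold, *Hamiltonian Carleman approximation and the density property for coadjoint orbits*, Ark. Mat. 60 (2022).
- [Fa] G. Farré, *Analytic weakly mixing diffeomorphisms on odd dimensional spheres*, arXiv:2107.02313.
- [FK1] B. Fayad, A. Katok, *Constructions in elliptic dynamics*, Ergodic Theory Dynam. Systems 24 (2004).
- [FK2] B. Fayad, A. Katok, *Analytic uniquely ergodic volume preserving maps on odd spheres*, Comment. Math. Helv. 89 (2014).
- [Fl] A. Florio, *Sur les pseudo-rotations analytiques de surfaces (d'après Berger)*, Séminaire Bourbaki, no. 1254, June 2026.
- [Fo] B. Fortune, *A symplectic fixed point theorem for $\mathbb{CP}^n$*, Invent. Math. 81 (1985).
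- [Hö] L. Hörmander, *An Introduction to Complex Analysis in Several Variables*, 3rd ed., North-Holland, 1990.
- [HK] G. Huang, F. Kutzschebauch, *Holomorphic approximation for Hamiltonian diffeomorphism groups via the symplectic density property*, arXiv:2610.13718.
- [Ka] A. Katok, *Ergodic perturbations of degenerate integrable Hamiltonian systems*, Math. USSR Izv. 7 (1973).
- [Ke] A. Kechris, *Classical Descriptive Set Theory*, Springer, 1995.
- [LS] F. Le Roux, S. Seyfaddini, *The Anosov–Katok method and pseudo-rotations in symplectic dynamics*, J. Fixed Point Theory Appl. 24 (2022), article 36.
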